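\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rL}{\mathrm{L}}
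\newcommand{\rC}{\mathrm{C}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\omin}{\otimes_{\min}}

\begin{document}

\title[Malleability and amenability of weakly exact factors]{Malleability and amenability of \\ weakly exact factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a weakly exact factor $M$ of arbitrary type is amenable as soon as an s-malleable deformation of $M \ovt M$ carries $M \otimes 1$ onto $1 \otimes M$. Consequently, the hyperfinite factor is the only weakly exact s-malleable $\II_1$ factor with separable predual. This settles the strong form of a question of Popa for weakly exact factors, and in particular for the factors of all exact groups. The main tool is a reflection principle for pairs of tensor factors, which requires neither spectral gap nor rigidity. For arbitrary $\II_1$ factors, we reach the same conclusion when the deformation is H\"older continuous of exponent greater than $1/2$ on a generating set. We also show that every s-malleable deformation of a factor $M$ inside $M \ovt N$ is weakly inner on $M$ when $N$ has the weak$^*$ completely bounded approximation property.
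\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection*{Introduction}
The flip $x \otimes y \mapsto y \otimes x$ of $M \ovt M$ is a sensitive test of amenability. Connes \cite[Theorem 5.1]{Co76} showed that the hyperfinite factor $R$ is the only $\II_1$ factor with separable predual whose flip is approximately inner. The factor $R$ has a second property of this kind: the two legs of $R \ovt R$ can be exchanged by a continuous motion. This is the \emph{malleability} discovered by Popa \cite{Po01, Po03}, on which the deformation/rigidity theory of Bernoulli shifts rests. In its strong version, the motion is a flow which is reversed by a reflection (see \cite{Po06a} and \cite[Definition 3.1]{Va06}).

\begin{definition}
Let $M$ and $N$ be factors, regarded as subfactors of $M \ovt N$.
\begin{itemize}
\item An \emph{s-malleable deformation of $M$ inside $M \ovt N$} is a pair $(\alpha, \beta)$, where $\alpha : \R \to \Aut(M \ovt N)$ is a continuous action and $\beta \in \Aut(M \ovt N)$ satisfies
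$$\beta^2 = \id, \qquad \beta|_M = \id_M, \qquad \beta \circ \alpha_t = \alpha_{-t} \circ \beta \quad \text{for all } t \in \R.$$
\item The factor $M$ is \emph{s-malleable} if it has an s-malleable deformation inside $M \ovt M$ with $\alpha_1(x \otimes 1) = 1 \otimes x$ for all $x \in M$.
\end{itemize}
\end{definition}

Popa asked whether malleability singles out $R$, as approximate innerness of the flip does (see the problem list \cite{Po13}). We study the strong form of this question, in which the reflection is part of the data.

\begin{itemize}
\item [(Q)] Is every s-malleable factor amenable?
\end{itemize}

The usual obstructions to malleability come from some rigidity of $M$. For instance, a full $\II_1$ factor is not s-malleable, by the spectral gap argument of \cite[Theorem 5.1]{Po06b}. Isono and Marrakchi \cite{IM19} extended this type of rigidity to full tensor factors of arbitrary type. Nonamenability alone provides no such gap: the $M$-bimodule $\rL^2(M \ovt M)$ is a multiple of the identity bimodule, and $M$ may have many central sequences. To our knowledge, (Q) has not been answered for any class of factors defined only by an approximation property.

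\subsection*{Statement of the main results}
We answer (Q) for all factors that are \emph{weakly exact} in the sense of Kirchberg \cite{Ki95}. This class contains every factor with a weakly dense exact $\rC^*$-subalgebra, and hence every factor of the form $\rL(\Gamma)$ or $\rL^\infty(X) \rtimes \Gamma$ with $\Gamma$ exact. For separable preduals, it is stable under tensor products, increasing unions, crossed products by exact groups \cite{Is12} and amalgamated free products \cite{To24}.

To an s-malleable deformation $(\alpha, \beta)$ of $M$ inside $M \ovt N$, we associate the $M$-$M$-bimodules
\begin{equation}\label{eq-Ht}
\cH_t = \rL^2(M \ovt N), \qquad x \cdot \xi \cdot y = x \, \xi \, \alpha_t(y) \qquad (t \in \R).
\end{equation}
The bimodule $\cH_0$ is a multiple of $\rL^2(M)$. At the other extreme, $\cH_t$ is weakly contained in the coarse bimodule whenever $\alpha_t(M) \subset N$. Our first result says that the deformation can reach such a position only if $M$ is amenable.

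\begin{letterthm}\label{main-exact}
Let $M$ and $N$ be weakly exact factors of arbitrary type, and let $(\alpha, \beta)$ be an s-malleable deformation of $M$ inside $M \ovt N$. If $\cH_t$ is weakly contained in the coarse bimodule for some $t \in \R$, then $M$ is amenable.

In particular, every weakly exact s-malleable factor is amenable.
\end{letterthm}

Together with Connes' theorem, this gives a new characterization of $R$.

\begin{lettercor}\label{main-cor}
A weakly exact $\II_1$ factor with separable predual is s-malleable if and only if it is isomorphic to $R$. In particular, if $\Gamma$ is an infinite countable exact icc group, then $\rL(\Gamma)$ is s-malleable if and only if $\Gamma$ is amenable.
\end{lettercor}

The reflection enters the proof through the identity $\alpha_t \circ \beta = \alpha_{t/2} \circ \beta \circ \alpha_{-t/2}$, as it does in Popa's doubling and transversality arguments \cite{Po03, Po06a}. We combine it with the observation of Isono and Marrakchi \cite[Section 4]{IM19}, following \cite{BMO19}, that the basic construction of a tensor factor is weakly contained in the identity bimodule. These two facts show that if $\cH_t$ is weakly coarse, then so is the fusion square of $\cH_{t/2}$. For a general bimodule, this is much weaker than being weakly coarse. The new step is to extract the square root. It is carried out in Theorem \ref{thm-reflection}, a reflection principle for an arbitrary pair of tensor factors, and it is the only place where weak exactness is used.

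We do not know how to remove that hypothesis, so we do not settle (Q) for factors that are not weakly exact. We also make no claim about paths of automorphisms without a reflection. Our next result does apply to all $\II_1$ factors. It shows that a counterexample to (Q) would have to be very irregular in the time variable.

\begin{letterthm}\label{main-regular}
Let $M$ and $N$ be arbitrary $\II_1$ factors, and let $(\alpha, \beta)$ be an s-malleable deformation of $M$ inside $M \ovt N$ with $\alpha_1(M) \subset N$.
\begin{itemize}
\item [$(\rm i)$] Let $u_1, \dots, u_m \in \mathcal U(M)$ and put $r = \frac1m \| \sum_{k} u_k \otimes (u_k^*)^{\op} \|_{\min}$. For every even integer $n \geq 2$, we have
$$\frac1m \sum_{k = 1}^m \| \alpha_{1/n}(u_k) - u_k \|_2^2 \geq 2 \left(1 - r^{1/n}\right).$$
\item [$(\rm ii)$] The elements $x \in M$ such that $\|\alpha_t(x) - x\|_2 = o(|t|^{1/2})$ as $t \to 0$ generate an amenable von Neumann algebra.
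\end{itemize}
\end{letterthm}

Thus (Q) has a positive answer for every deformation of a $\II_1$ factor $M$ whose generator is defined on a weakly dense subalgebra of $M$. The proof of Theorem \ref{main-regular} borrows the mechanism of the quantum Zeno effect \cite{MS77}. Frequent projections onto the moving subfactor $\alpha_t(M)$ drag its elements along, and each projection is a limit of averages of inner automorphisms.

Our last result concerns deformations with no condition at time $1$. Under a stronger approximation property for $N$, and with no assumption on $M$, the restriction of $\alpha_t$ to $M$ is always weakly inner in the following sense.

\begin{letterthm}\label{main-cbap}
Let $M$ be an arbitrary factor and $N$ a factor with the weak$^*$ completely bounded approximation property. For every s-malleable deformation of $M$ inside $M \ovt N$ and every $t \in \R$, the bimodule $\cH_t$ weakly contains $\rL^2(M)$.
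\end{letterthm}

\tableofcontents

\section{Preliminaries}

\subsection*{Basic notations}
The symbols $\odot$, $\omin$ and $\ovt$ stand for the algebraic, minimal and von Neumann tensor products. For a von Neumann algebra $M$, we write $\lambda$ and $\rho$ for the left and right actions on the standard form $\rL^2(M)$. Every $\theta \in \Aut(M)$ has a canonical unitary implementation $U_\theta$, which satisfies $U_\theta(x \xi y) = \theta(x) U_\theta(\xi) \theta(y)$. A subfactor $Q$ of a factor $\cM$ is a \emph{tensor factor} if $\cM = Q \ovt Q^c$, where $Q^c = Q' \cap \cM$.

\subsection*{Bimodules}
A $P$-$Q$-bimodule is a Hilbert space $\cH$ with a unital $\ast$-representation $\pi_\cH$ of $P \odot Q^{\op}$ which is normal in each variable. We write $\cH \prec \cK$, and say that $\cH$ is \emph{weakly contained} in $\cK$, if $\|\pi_\cH(T)\| \leq \|\pi_\cK(T)\|$ for all $T \in P \odot Q^{\op}$. We call $\cH$ \emph{weakly coarse} if $\|\pi_\cH(T)\| \leq \|T\|_{\min}$ for all such $T$. Both properties pass to von Neumann subalgebras of $P$ and $Q$, and neither is affected by taking nonzero multiples.

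We use two standard facts. A von Neumann algebra $M$ is amenable if and only if the $M$-$M$-bimodule $\rL^2(M)$ is weakly coarse \cite{EL77, Co76} (see also \cite{BO08}). Connes fusion preserves weak containment in each variable \cite{AD95}. The second fact is needed only in Section \ref{sec-cbap}.

\begin{lem}\label{lem-limit}
Let $\cH_t$ be as in \eqref{eq-Ht} and let $t_n \to 0$. For every $T \in M \odot M^{\op}$, we have
$$\|\pi_{\rL^2(M)}(T)\| \leq \liminf_n \|\pi_{\cH_{t_n}}(T)\|.$$
\end{lem}

\begin{proof}
We have $\alpha_{t_n}(y) \to y$ $\sigma$-weakly for all $y \in M$, so $\pi_{\cH_{t_n}}(T) \to \pi_{\cH_0}(T)$ in the weak operator topology. The bimodule $\cH_0 = \rL^2(M) \otimes \rL^2(N)$ is a multiple of $\rL^2(M)$.
\end{proof}

\subsection*{Weak exactness}
A von Neumann algebra $M$ is \emph{weakly exact} if the following holds \cite{Ki95, Oz04}. Let $B$ be a unital $\rC^*$-algebra with a closed ideal $J$, and let $\pi$ be a representation of $M \omin B$ which is normal on $M$ and vanishes on $M \odot J$. Then the induced representation of $M \odot (B/J)$ is continuous for the minimal norm.

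Clearly $M$ is weakly exact if and only if $M^{\op}$ is. A group von Neumann algebra $\rL(\Gamma)$ is weakly exact if and only if $\Gamma$ is exact \cite{Oz04}. We recall the proof of the following known reformulation (see \cite[Chapter 14]{BO08}).

\begin{lem}\label{lem-exact}
Let $M$ be weakly exact and $B$ a unital $\rC^*$-algebra. Let $\pi : M \omin B \to \B(\cH)$ be a unital representation which is normal on $M$. Then the map
$$M \odot \pi(B)'' \to \B(\cH) : x \otimes d \mapsto \pi(x) d$$
is continuous for the minimal norm.
\end{lem}

\begin{proof}
Put $D = \pi(B)''$ and let $I$ be the directed set of $\ast$-strong neighborhoods of $0$ in $D$. Let $C \subset \ell^\infty(I, B)$ be the $\rC^*$-algebra of bounded nets $(b_i)_i$ such that $\pi(b_i)$ converges $\ast$-strongly. The limit map $q : C \to D$ is a $\ast$-homomorphism, and it is onto by Kaplansky's theorem. For a finite sum $T = \sum_k x_k \otimes b_k \in M \odot C$ with $b_k = (b_{k, i})_i$, we have
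$$\Big\| \sum_k \pi(x_k) q(b_k) \Big\| \leq \sup_i \Big\| \sum_k x_k \otimes b_{k, i} \Big\|_{\min} \leq \|T\|_{\min}.$$
We obtain a representation of $M \omin C$ which is normal on $M$ and vanishes on $M \odot \ker q$. Since $C/\ker q = D$, weak exactness gives the conclusion.
\end{proof}

A von Neumann algebra $N$ has the \emph{weak$^*$ completely bounded approximation property} (W$^*$CBAP) if there is a net of normal finite rank maps $\theta_i : N \to N$ with $c = \sup_i \|\theta_i\|_{\mathrm{cb}} < \infty$ and $\theta_i(z) \to z$ $\sigma$-weakly for all $z \in N$.

\begin{rem}\label{rem-cbap}
It is well known that the W$^*$CBAP implies weak exactness. Indeed, let $\pi$, $B$ and $J$ be as in the definition, with $N$ in place of $M$. Since $\theta_i$ has finite rank, $\theta_i \otimes \id$ maps the kernel of $N \omin B \to N \omin (B/J)$ into $N \odot J$. Hence $\|\pi((\theta_i \otimes \id)(T))\| \leq c \|\dot T\|_{\min}$ for every $T \in N \odot B$ with image $\dot T$ in $N \odot (B/J)$. As $\pi$ is normal on $N$, passing to the limit gives $\|\pi(T)\| \leq c \|\dot T\|_{\min}$.
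\end{rem}

\subsection*{The bimodule of a tensor factor}
Let $Q$ be a tensor factor of a factor $\cM$. We consider the $\cM$-$\cM$-bimodule
$$\cK_Q = \rL^2(\cM) \otimes_Q \rL^2(\cM) = \rL^2(Q) \otimes \rL^2(Q^c) \otimes \rL^2(Q^c).$$
For $a, a' \in Q$ and $b, b' \in Q^c$, the actions are given by
$$(a \otimes b)(\zeta \otimes \eta_1 \otimes \eta_2)(a' \otimes b') = a \zeta a' \otimes b \eta_1 \otimes \eta_2 b'.$$
As an $\cM$-$Q$-bimodule, $\cK_Q$ is a multiple of $\rL^2(\cM)$. For separable preduals, the next lemma is contained in \cite[Proposition 4.3]{IM19}. We give a direct proof.

\begin{lem}\label{lem-tensor-factor}
We have $\cK_Q \prec \rL^2(\cM)$ as $\cM$-$\cM$-bimodules.
\end{lem}

\begin{proof}
Put $L = Q^c$ and let $A \subset \B(\rL^2(L))$ be the $\rC^*$-algebra generated by $\lambda(L)$ and $\rho(L)$. Since $L$ is a factor, $L \odot L^{\op} \to A$ is injective. By minimality of the spatial norm, there is a $\ast$-homomorphism
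$$\kappa : A \to \B(\rL^2(L) \otimes \rL^2(L)), \qquad \kappa(\lambda(b)\rho(b')) = \lambda(b) \otimes \rho(b').$$

Fix unit vectors $\zeta \in \rL^2(Q)$ and $\eta \in \rL^2(L) \otimes \rL^2(L)$, and put $\xi = \zeta \otimes \eta \in \cK_Q$. The state $\omega = \langle \kappa(\, \cdot \,) \eta, \eta \rangle$ on $A$ is the pointwise limit of a net of normal states $\omega_i$ on $\B(\rL^2(L))$. The restrictions of $\omega$ to $\lambda(L)$ and $\rho(L)$ are normal. After taking convex combinations, we may therefore assume that the restrictions of $\omega_i$ to these two algebras converge in norm. Let $\omega_\zeta$ be the vector state of $\zeta$, and define states on $\cM \odot \cM^{\op}$ by
$$F_i(T) = (\omega_\zeta \otimes \omega_i)(\pi_{\rL^2(\cM)}(T)), \qquad F(T) = \langle \pi_{\cK_Q}(T) \xi, \xi \rangle.$$
Then $F_i(x \otimes y^{\op}) \to F(x \otimes y^{\op})$ for all $x, y \in Q \odot L$. Moreover, the restrictions of $F_i$ to $\cM \otimes 1$ and $1 \otimes \cM^{\op}$ converge in norm to those of $F$, which are normal.

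Let $G$ be any of the states $F_i$ or $F$. For contractions $x, x', y, y' \in \cM$, the Cauchy--Schwarz inequality gives
$$|G(x \otimes y^{\op} - x' \otimes y'^{\op})| \leq G(|x - x'|^2 \otimes 1)^{1/2} + G(1 \otimes |(y - y')^{\op}|^2)^{1/2}.$$
By Kaplansky's theorem, it follows that $F_i \to F$ pointwise on all of $\cM \odot \cM^{\op}$. Thus $|F(T)| \leq \|\pi_{\rL^2(\cM)}(T)\|$ for all $T$.

Now extend both representations to $\cM \otimes_{\max} \cM^{\op}$. If $\pi_{\rL^2(\cM)}(T) = 0$, then $F(T^*T) = 0$, that is, $\pi_{\cK_Q}(T)\xi = 0$. The vectors $\xi = \zeta \otimes \eta$ are total in $\cK_Q$, so $\pi_{\cK_Q}(T) = 0$. This proves the weak containment.
\end{proof}

\section{A reflection principle for tensor factors}

Let $\cM = P \ovt N$ and let $\cK$ be an $\cM$-$\cM$-bimodule. We compare ${}_P\cK_{\cM}$ with the $P$-$\cM$-bimodule
$$\widetilde \cK = \cK \otimes_P \rL^2(\cM) = \cK \otimes \rL^2(N), \qquad x (\xi \otimes \eta)(y \otimes z) = x \xi y \otimes \eta z,$$
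where $x, y \in P$ and $z \in N$. In $\widetilde \cK$, the right action of $N$ has been moved to a separate tensor leg. The next proposition shows that this loses nothing when $\cK \prec \rL^2(\cM)$. Its second item uses exactness to pass from a $\rC^*$-algebra to its weak closure, a device familiar from \cite{Oz03}.

\begin{prop}\label{prop-key}
Let $P$ and $N$ be factors with $N$ weakly exact, and put $\cM = P \ovt N$. Let $\cK$ be an $\cM$-$\cM$-bimodule with $\cK \prec \rL^2(\cM)$.
\begin{itemize}
\item [$(\rm i)$] We have $\|\pi_\cK(T)\| \leq \|\pi_{\widetilde \cK}(T)\|$ for all $T \in P \odot (P \odot N)^{\op}$.
\item [$(\rm ii)$] If $P$ is weakly exact and ${}_P\cK_P$ is weakly coarse, then ${}_P\cK_\cM$ is weakly coarse.
\item [$(\rm iii)$] If $N$ has the W$^*$CBAP, then ${}_P\cK_\cM \prec {}_P\widetilde \cK_\cM$.
\end{itemize}
\end{prop}

\begin{proof}
$(\rm i)$ Let $A \subset \B(\rL^2(P))$ be the $\rC^*$-algebra generated by $\lambda(P)$ and $\rho(P)$. On $\rL^2(\cM) = \rL^2(P) \otimes \rL^2(N)$, the left action of $P$ and the right actions of $P$ and $N$ generate $A \omin N^{\op}$. Since $\cK \prec \rL^2(\cM)$, the corresponding three actions on $\cK$ define a representation
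$$\pi : A \omin N^{\op} \to \B(\cK),$$
which is normal on $N^{\op}$. By Lemma \ref{lem-exact}, applied to $N^{\op}$, the product map extends to a $\ast$-homomorphism
\begin{equation}\label{eq-product-map}
\mu : \pi(A) \omin N^{\op} \to \B(\cK).
\end{equation}
For $T \in P \odot (P \odot N)^{\op}$, the operator $\pi_{\widetilde \cK}(T)$ lies in $\pi(A) \odot N^{\op} \subset \B(\cK \otimes \rL^2(N))$, and $\mu(\pi_{\widetilde \cK}(T)) = \pi_\cK(T)$. This proves $(\rm i)$.

$(\rm ii)$ Since ${}_P\cK_P$ is weakly coarse, $\pi(A)$ is a quotient of $P \omin P^{\op}$. Composing with \eqref{eq-product-map}, we obtain a representation on $\cK$ of
$$P \omin B, \qquad \text{where } B = P^{\op} \omin N^{\op}.$$
It restricts to the left action on $P$, which is normal. The image of $B$ generates the right action of $\cM$ as a von Neumann algebra. By Lemma \ref{lem-exact}, now applied to $P$, the representation of $P \odot \cM^{\op}$ on $\cK$ is continuous for the minimal norm.

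$(\rm iii)$ Choose $\theta_i$ and $c$ as in the definition of the W$^*$CBAP. For $z \in \cM$, the elements $(\id_P \otimes \theta_i)(z)$ belong to $P \odot N$. They are uniformly bounded and converge to $z$ on every product functional, hence $\sigma$-weakly. Given a finite sum $T = \sum_k x_k \otimes z_k^{\op} \in P \odot \cM^{\op}$, put
$$T_i = \sum_k x_k \otimes \big((\id_P \otimes \theta_i)(z_k)\big)^{\op}.$$
Then $\pi_\cK(T_i) \to \pi_\cK(T)$ in the weak operator topology. On the other hand, $\pi_{\widetilde \cK}(T) \in \B(\cK) \ovt N^{\op}$ and
$$\pi_{\widetilde \cK}(T_i) = (\id_{\B(\cK)} \otimes \theta_i^{\op})(\pi_{\widetilde \cK}(T)).$$
By $(\rm i)$, we get
$$\|\pi_\cK(T)\| \leq \sup_i \|\pi_{\widetilde \cK}(T_i)\| \leq c \, \|\pi_{\widetilde \cK}(T)\|.$$
Applying this to $(T^*T)^n$ and letting $n \to \infty$ removes the constant $c$.
\end{proof}

We can now prove the reflection principle. If $P$ is weakly coarse with respect to its mirror image, then it is weakly coarse with respect to the mirror.

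\begin{thm}\label{thm-reflection}
Let $P$ and $Q$ be tensor factors of a factor $\cM$, with $P$ and $P^c$ weakly exact. Let $\gamma \in \Aut(\cM)$ fix $Q$ pointwise. If ${}_P\rL^2(\cM)_{\gamma(P)}$ is weakly coarse, then so is ${}_P\rL^2(\cM)_Q$.
\end{thm}

\begin{proof}
Put $\cK = \cK_Q$. By Lemma \ref{lem-tensor-factor}, we have $\cK \prec \rL^2(\cM)$. Hence ${}_P\cK_{\gamma(P)}$ is weakly coarse.

Since $\gamma$ fixes $Q$ pointwise, it preserves $Q^c$, and $\gamma = \id_Q \otimes \gamma_0$ for some $\gamma_0 \in \Aut(Q^c)$. The unitary $V = 1 \otimes 1 \otimes U_{\gamma_0}$ on $\cK = \rL^2(Q) \otimes \rL^2(Q^c) \otimes \rL^2(Q^c)$ satisfies
$$V(x \xi y) = x \, V(\xi) \, \gamma(y) \qquad \text{for all } x, y \in \cM \text{ and } \xi \in \cK.$$
This is immediate for elementary tensors $x$ and $y$, and it extends by normality. Thus $V$ identifies ${}_P\cK_P$ with ${}_P\cK_{\gamma(P)}$, along $\gamma : P \to \gamma(P)$. So ${}_P\cK_P$ is weakly coarse.

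By Proposition \ref{prop-key} $(\rm ii)$, the bimodule ${}_P\cK_\cM$ is weakly coarse, and hence so is its restriction ${}_P\cK_Q$. The latter is a multiple of ${}_P\rL^2(\cM)_Q$.
\end{proof}

\section{Proofs of Theorem \ref{main-exact} and Corollary \ref{main-cor}}

\begin{proof}[Proof of Theorem \ref{main-exact}]
{\bf Proof of the first statement.} Put $\cM = M \ovt N$ and assume that $\cH_t$ is weakly coarse. We claim that $\cH_{t/2}$ is weakly coarse. The subfactor $Q = \alpha_{t/2}(M)$ is a tensor factor of $\cM$. The automorphism
$$\gamma = \alpha_{t/2} \circ \beta \circ \alpha_{-t/2} = \alpha_t \circ \beta$$
fixes $Q$ pointwise and satisfies $\gamma(M) = \alpha_t(M)$. Our assumption says that ${}_M\rL^2(\cM)_{\gamma(M)}$ is weakly coarse. By Theorem \ref{thm-reflection}, so is ${}_M\rL^2(\cM)_Q$, which is the claim.

By induction, $\cH_{2^{-n}t}$ is weakly coarse for every $n \in \N$. Lemma \ref{lem-limit} now shows that $\rL^2(M)$ is weakly coarse. Therefore $M$ is amenable.

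{\bf Proof of the second statement.} If $\alpha_1(M) \subset N$, then the left and right actions on $\cH_1 = \rL^2(M) \otimes \rL^2(N)$ take place on different tensor legs, so $\cH_1$ is weakly coarse. This applies with $N = M$ when $M$ is s-malleable.
\end{proof}

\begin{rem}
Theorem \ref{main-exact} is not a formal consequence of the relations between $\alpha$ and $\beta$. The nonamenable factor $M = \rL(\F_\infty)$ has the W$^*$CBAP. It has an s-malleable deformation inside the free product $M \ast M$ which carries the first copy onto the second (see \cite{Po06b}), and the corresponding bimodule $\cH_1$ is a multiple of the coarse bimodule. Our proof uses the tensor product structure twice: for $Q$ in Lemma \ref{lem-tensor-factor}, and for $P$ in Proposition \ref{prop-key}.
\end{rem}

For the converse in Corollary \ref{main-cor}, we need a deformation of $R$ in the ordinary tensor square, as opposed to the graded one. We take a product type flow, as in \cite{Po01}, and choose the matrix size so that a reflection exists.

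\begin{lem}\label{lem-R}
The hyperfinite $\II_1$ factor $R$ is s-malleable.
\end{lem}

\begin{proof}
On $\C^3 \otimes \C^3$, let $S$ be the flip and put $W = 1 \otimes \operatorname{diag}(1, 1, -1)$. These are selfadjoint unitaries with $\Tr(S) = \Tr(W) = 3$. The unitary $U = SW$ satisfies $WUW = U^*$ and $U(x \otimes 1)U^* = 1 \otimes x$ for all $x \in \mathbf M_3(\C)$.

Put $E = \ker(U + 1)$. We have $S = W$ on $\ker(U - 1)$ and $S = -W$ on $E$, and both subspaces are invariant under $W$. For $z \notin \R$, the operators $S$ and $W$ both exchange $\ker(U - z)$ and $\ker(U - \overline z)$. Hence
$$0 = \Tr(S) - \Tr(W) = -2\Tr(W|_E).$$
So there is a selfadjoint unitary $Z$ on $E$ which anticommutes with $W|_E$. Define $h = \pi Z$ on $E$ and $h = \arg(U)$ on $E^\perp$, where the argument is taken in $(-\pi, \pi)$. Then $h$ is selfadjoint, $e^{\ri h} = U$ and $WhW = -h$.

Write $R$ as the infinite tensor product of copies of $\mathbf M_3(\C)$ with respect to the trace. Then $R \ovt R$ is the infinite tensor product of copies of $\mathbf M_3(\C) \otimes \mathbf M_3(\C)$. The automorphisms $\alpha_t = \bigotimes_\N \Ad(e^{\ri t h})$ and $\beta = \bigotimes_\N \Ad(W)$ have the required properties.
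\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
By \cite{Co76}, every amenable $\II_1$ factor with separable predual is isomorphic to $R$. The first statement therefore follows from Theorem \ref{main-exact} and Lemma \ref{lem-R}. If $\Gamma$ is an exact icc group, then $\rL(\Gamma)$ is weakly exact, and it is amenable if and only if $\Gamma$ is. This gives the second statement.
\end{proof}

\section{Regular deformations: proof of Theorem \ref{main-regular}}

In this section, $M$ and $N$ are arbitrary $\II_1$ factors, $\tau$ is the trace of $\cM = M \ovt N$, and $(\alpha, \beta)$ is an s-malleable deformation of $M$ inside $\cM$ with $\alpha_1(M) \subset N$. Let $\rE_t : \cM \to \alpha_t(M)$ be the trace preserving conditional expectation, so that $\rE_t = \alpha_t \circ \rE_0 \circ \alpha_{-t}$. Put
$$\phi_t = \rE_0 \circ \alpha_t|_M : M \to M.$$
This map extends to a contraction of $\rL^2(M)$ with adjoint $\phi_{-t}$. Since $\rE_0 \circ \beta = \rE_0$ and $\beta|_M = \id_M$, we have $\phi_{-t} = \phi_t$. So $\phi_t$ is selfadjoint, and
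\begin{equation}\label{eq-energy}
\langle (1 - \phi_t) x, x \rangle = \frac12 \|\alpha_t(x) - x\|_2^2 \qquad \text{for all } x \in M.
\end{equation}

\begin{lem}\label{lem-zeno}
For every integer $n \geq 1$ and every finite sum $\sum_k x_k \otimes y_k^{\op} \in M \odot M^{\op}$, we have
$$\Big| \sum_k \tau\big(\phi_{1/n}^{\,n}(x_k) \, y_k\big) \Big| \leq \Big\| \sum_k x_k \otimes y_k^{\op} \Big\|_{\min}.$$
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of maps $\cM \to \cM$ which are pointwise $\|\cdot\|_2$-limits of convex combinations of inner automorphisms. Its elements are $\|\cdot\|_2$-contractions. The set $\mathcal C$ is stable under composition and under conjugation by $\Aut(\cM)$. By Dixmier's averaging theorem in $N$, it contains $\rE_0 = \id_M \otimes \tau$. Hence it contains every $\rE_t$.

For $v \in \mathcal U(\cM)$ and $x, y \in M$, we have
$$\tau(v x v^* \alpha_1(y)) = \langle x \, v^* \, \alpha_1(y), v^* \rangle.$$
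This is a coefficient of the unit vector $v^*$ in the weakly coarse bimodule $\cH_1$. Taking convex combinations and limits, we get
\begin{equation}\label{eq-inner}
\Big| \sum_k \tau\big(\Phi(x_k) \, \alpha_1(y_k)\big) \Big| \leq \Big\| \sum_k x_k \otimes y_k^{\op} \Big\|_{\min} \qquad \text{for all } \Phi \in \mathcal C.
\end{equation}

Put $t = 1/n$. For $x \in M$ and $j \geq 1$, we have
$$\rE_{jt}(\alpha_{(j - 1)t}(x)) = \alpha_{jt}(\phi_{-t}(x)) = \alpha_{jt}(\phi_t(x)).$$
Therefore $\Phi = \rE_{nt} \circ \cdots \circ \rE_{2t} \circ \rE_t \in \mathcal C$ satisfies $\Phi|_M = \alpha_1 \circ \phi_t^{\,n}$. Since $\alpha_1$ preserves $\tau$, the lemma follows from \eqref{eq-inner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-regular}]
$(\rm i)$ Let $\nu$ be the average of the spectral measures of $\phi_{1/n}$ associated with the unit vectors $u_1, \dots, u_m$. It is a probability measure on $[-1, 1]$. Since $n$ is even, Jensen's inequality and Lemma \ref{lem-zeno} give
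$$\Big( \int s \, \mathrm d\nu(s) \Big)^n \leq \int s^n \, \mathrm d\nu(s) = \frac1m \sum_{k = 1}^m \tau\big(\phi_{1/n}^{\,n}(u_k) \, u_k^*\big) \leq r.$$
Hence $\int s \, \mathrm d\nu(s) \leq r^{1/n}$, and we conclude by \eqref{eq-energy}.

$(\rm ii)$ The elements in question form a unital $\ast$-subalgebra $\mathcal D \subset M$. Put $D = \mathcal D''$. For even $n$ and $s \in [-1, 1]$, we have $(1 - s^n)^2 \leq 1 - s^n \leq n(1 - s)$. By \eqref{eq-energy}, every $x \in \mathcal D$ satisfies
$$\|x - \phi_{1/n}^{\,n}(x)\|_2^2 \leq \frac n2 \|\alpha_{1/n}(x) - x\|_2^2 \to 0$$
as $n \to \infty$ along the even integers. The maps $\phi_{1/n}^{\,n}$ are $\|\cdot\|_2$-contractions, so the convergence $\phi_{1/n}^{\,n}(x) \to x$ holds for all $x \in D$.

By Lemma \ref{lem-zeno}, the state $x \otimes y^{\op} \mapsto \tau(xy)$ on $D \odot D^{\op}$ is continuous for the minimal norm. Its GNS representation is the identity bimodule $\rL^2(D)$. Thus $\rL^2(D)$ is weakly coarse, and $D$ is amenable.
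\end{proof}

\section{Weak innerness of tensor deformations: proof of Theorem \ref{main-cbap}}\label{sec-cbap}

The proof of Theorem \ref{main-exact} followed the weakly coarse bimodules towards time $0$. With the W$^*$CBAP, we can compare the bimodules $\cH_t$ directly. We write $\cH^{\otimes n}$ for the $n$-fold fusion power of $\cH$ over $M$.

\begin{proof}[Proof of Theorem \ref{main-cbap}]
Put $\cM = M \ovt N$. The unitary $U_\beta$ gives an isomorphism
\begin{equation}\label{eq-symmetry}
\cH_s \cong \cH_{-s} \qquad \text{for all } s \in \R.
\end{equation}
The unitary $U_{\alpha_s}$ identifies $\cH_t$ with $\rL^2(\cM)$ endowed with the actions $\alpha_s(x) \, \xi \, \alpha_{s + t}(y)$. Hence $\cH_s \otimes_M \cH_t$ is isomorphic to $\cK_{\alpha_s(M)}$ endowed with the actions $x \, \xi \, \alpha_{s + t}(y)$. By Lemma \ref{lem-tensor-factor}, we get $\cH_s \otimes_M \cH_t \prec \cH_{s + t}$. By induction,
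\begin{equation}\label{eq-powers}
\cH_s^{\otimes n} \prec \cH_{ns} \qquad \text{for all } s \in \R \text{ and } n \geq 1.
\end{equation}

Fix $s \in \R$ and put $\cK = \cK_{\alpha_s(M)}$. By Lemma \ref{lem-tensor-factor}, Remark \ref{rem-cbap} and Proposition \ref{prop-key} $(\rm iii)$, we have
$${}_M\cK_\cM \prec {}_M\big(\cK \otimes_M \rL^2(\cM)\big)_\cM.$$
Restrict the right actions to $\alpha_s(M)$, which we identify with $M$ through $\alpha_s$. The left hand side becomes a multiple of $\cH_s$. Since ${}_M\cK_M \cong \cH_s \otimes_M \cH_{-s}$, the right hand side becomes $\cH_s \otimes_M \cH_{-s} \otimes_M \cH_s$. In view of \eqref{eq-symmetry}, we obtain
$$\cH_s \prec \cH_s^{\otimes 3}.$$
Iterating and using \eqref{eq-powers}, we find that $\cH_s \prec \cH_s^{\otimes 3^k} \prec \cH_{3^k s}$ for all $k \geq 1$.

Now fix $t \in \R$ and take $s = 3^{-k}t$. Then $\cH_{3^{-k}t} \prec \cH_t$ for all $k \geq 1$, and Lemma \ref{lem-limit} gives $\rL^2(M) \prec \cH_t$.
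\end{proof}

\end{document}
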